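# A Subexponential Simulation of Quantum Protocols under Product Distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every two-party quantum protocol that exchanges $c$ qubits, in any number of rounds and without prior entanglement, can be simulated on independent inputs with $2^{O(\sqrt c)}$ classical bits. More precisely, under any product distribution, a deterministic protocol of cost $2^{O(\sqrt c)}\cdot\mathrm{poly}(1/\epsilon)$ approximates the acceptance probability with mean squared error $\epsilon^2$. To our knowledge, the best previous bound for interactive protocols was the generic $2^{O(c)}$, which is tight for correlated inputs.

It follows that no Boolean function has quantum communication $O(\log n)$ and classical communication $n^{\Omega(1)}$ under a product distribution. Such a separation needs $\Omega(\log n)$ bits of mutual information between the inputs. The main tool is a tail bound on the eigenvalues of a mixture of product states, which is strong enough to support a hybrid argument over all the rounds.

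## 1 Introduction

A basic problem in communication complexity is to replace qubits by bits. Alice holds $x\in\mathcal X$, Bob holds $y\in\mathcal Y$, and a quantum protocol between them accepts with probability $p(x,y)$. We study the average-case version of the problem in which the inputs are independent.

**Definition 1.1 (Simulation under a product distribution).** A deterministic classical protocol *$\epsilon$-simulates* the quantum protocol under $\mu\times\nu$ if its transcript determines a number $\tilde p(x,y)\in[0,1]$ such that
$$\mathbb E_{x\sim\mu,\,y\sim\nu}\big(p(x,y)-\tilde p(x,y)\big)^2\le\epsilon^2 .$$

This is the communication counterpart of the simulation conjecture of Aaronson and Ambainis [AA14], recently proved by Turturean [Tur26], which says that quantum query algorithms can be simulated on most inputs with polynomial overhead. There, all input bits are independent. Here the marginals $\mu$ and $\nu$ are arbitrary, so each input may be highly structured, and only the two players are independent of each other.

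**Problem Status.** A protocol with $c$ qubits can always be simulated with $2^{O(c)}$ bits [Kre95]. For correlated inputs this is tight: Raz [Raz99] and Klartag and Regev [KR11] gave partial functions with quantum cost $O(\log n)$ and classical cost $n^{\Omega(1)}$. Gavinsky [Gav26] recently found a total function with polylogarithmic quantum cost and polynomial classical cost, and Le Gall [LG26] improved the parameters.

Under product distributions, the *one-way* case is well understood. Both the classical and the quantum cost, maximized over product distributions, are governed by the VC dimension [KNR99, ANTV99]. Boddu, Jain and Lin [BJL23] gave a simulation of linear cost for each fixed product distribution, which roughly doubles the error. Linear cost is impossible with interaction, because set disjointness under product distributions costs $\Theta(\sqrt n)$ bits but only $\tilde\Theta(n^{1/4})$ qubits [BFS86, BGK15]. For interactive protocols we know of no earlier upper bound below $2^{O(c)}$, even with two messages. In particular, a separation as strong as Raz's had not been ruled out for independent inputs.

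### 1.1 Our results

**Our result 1: A simulation for any number of rounds.**

**Theorem 1.2 (Informal version of Theorem 6.1).** *Under every product distribution, every quantum protocol with $c$ qubits can be $\epsilon$-simulated with $2^{O(\sqrt c)}\cdot\mathrm{poly}(1/\epsilon)$ bits.*

For example, $O(\log n)$ qubits can be replaced by $2^{O(\sqrt{\log n})}=n^{o(1)}$ bits. Conversely, a classical lower bound $D$ under a product distribution gives a quantum lower bound $\Omega(\log^2 D)$ at any smaller constant error.

**Our result 2: The correlation needed for a separation.**

**Corollary 1.3 (Informal version of Corollary 6.2).** *Suppose that the inputs have mutual information $k$, and that a Boolean function can be computed on them with $c$ qubits. Then it can be computed with $2^{O(\sqrt c+k)}$ bits, at the price of any constant increase in the error.*

Thus a separation of $O(\log n)$ versus $n^{\Omega(1)}$ requires $k=\Omega(\log n)$.

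**What we do not prove.** We do not obtain a polynomial simulation, which would be the full analogue of [Tur26]. For example, a separation of $O(\log^2 n)$ versus $n^{\Omega(1)}$ under a product distribution is not excluded. We also do not handle unlimited prior entanglement, so any shared EPR pairs must be counted in $c$.

### 1.2 Technical Overview

The proof has four phases.

**Phase 1 (Reduction to regular rectangles).** View Alice's row $p(x,\cdot)$ as a random vector. If some message of $K$ bits noticeably changes its second-moment matrix, she sends that message. Bob does the same for his column. Each message lowers the entropy of the squared singular values of $p$, which is $O(c)$ at the start. The players therefore soon reach a *regular* rectangle, where neither has such a message. It remains to show that $p$ is nearly constant there.

**Phase 2 (A hybrid argument).** Otherwise, $p$ correlates with a function $g=d^{-1/2}\sum_{a\le d}u_a(x)v_a(y)$, where the $u_a$ and the $v_a$ are orthonormal and $d$ is very large. We run the protocol on the input superposition $g$ and then uncompute. The resulting state has a large overlap with a product state.

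On the other hand, this state arises from a maximally entangled state of dimension $d$, tensored with the protocol's own state, by two local multiplication maps. If the maps had norm at most $\sqrt L$, the overlap would be at most $L/\sqrt d$. Their norms are not bounded, so we truncate them after every step of the protocol. If truncation at level $L$ discards mass $\delta$, each step contributes an error of about $\sqrt{L\delta}$. We therefore need $\delta\ll1/L$, which is much more than a bound on mutual information gives.

**Phase 3 (A tail bound).** The discarded mass is the weight of a mixture $\mathbb E[ww^\dagger\otimes tt^\dagger]$ on its unusually large eigenvalues, where $w$ is regular. We prove that this weight is at most $L^{-7/6}$.

We project $w\otimes t$ onto the large eigenspaces, rescale locally, and take the top singular vectors of the projection. By Phase 4, left and right singular vectors from two *independent* samples still have a large projection. We bound that projection from above by a dimension count for the first few singular vectors, and by the regularity of $w$ for the rest.

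**Phase 4 (A packing bound).** Suppose that the pairs $v_i\otimes t_i$ pass a test and all mismatched pairs $v_i\otimes t_{i'}$ pass it $\Gamma$ times less often. Under a condition on singular values, we show that the entropy per copy of the mixture of $(v_i\otimes t_i)^{\otimes k}$ drops by $\Omega(\log\Gamma)$ whenever $k$ doubles. In dimension $2^s$ this can happen only $O(s/\log\Gamma)$ times, which bounds the number of pairs.

Altogether we need $K=\mathrm{poly}(\Gamma)\cdot2^{O(c/\log\Gamma)}$, and we take $\log\Gamma\approx\sqrt c$.

### 1.3 Further Discussion and Related Work

**Product distributions.** Harsha, Jain and Radhakrishnan [HJR16] showed that classical cost under product distributions is at most about quadratic in the logarithm of the partition bound. That bound is not a lower bound on quantum cost, so their theorem does not apply here. The restriction to a single output bit matters, since search problems do exhibit exponential separations on independent inputs [GGJL25]. The query simulations of [BDST26, Tur26] rely on the coordinates of the Boolean cube, and we do not use them.

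**Origins of the techniques.** Conditioning until an entropy stabilizes is the method of correlation rounding [RT12] and of information-theoretic de Finetti theorems [BH13]. Barak, Kothari and Steurer [BKS17] connected mixtures of product states with large rectangles in low-rank matrices. Running a protocol on superposed inputs and uncomputing is due to [CDNT98], and quantum hybrid arguments go back to [BBBV97]. Our rescaling is in the spirit of [For02, Gur04]. Lemma 3.1 plays the role of a quantum blowing-up lemma [OW09], and tracking entropy under doubling is familiar from additive combinatorics [Tao10].

**Organization of the paper.** Section 2 defines the model and the notion of regularity. We then prove the four phases in reverse order: the packing bound in Section 3, the tail bound in Section 4, the hybrid argument in Section 5, and the classical protocol in Section 6.

## 2 Preliminary

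**Notations.** All probability spaces and dimensions are finite, and points of probability zero are discarded. We write $\log$ for the base-2 logarithm. Inner products are linear in the second argument. We write $|v|$ for the norm of a vector, and $\|A\|$, $\|A\|_F$, $\|A\|_1$ for the operator, Frobenius and trace norms. The positive part of a Hermitian matrix $A$ is $A_+$. For $\varphi\in F\otimes G$, its largest Schmidt coefficient is $\|\varphi\|_{\mathrm{op}}$.

Throughout, $\Gamma$ is an integer larger than a sufficiently large absolute constant $\Gamma_0$. We do not optimize constants.

### 2.1 Communication model

We use Yao's model [Yao93]. Each player has arbitrarily many private qubits, all initially $|0\rangle$. In each of $c\ge1$ steps, a designated player applies a unitary that depends on that player's input, and then sends one qubit. In a last step, one player applies such a unitary and measures an output qubit. The probability of outcome $1$ is $p(x,y)$.

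**Fact 2.1 ([Yao93, Kre95]).** *After $m$ qubits have been sent, the state has the form $\sum_{\tau\in\{0,1\}^m}a_\tau(x)\otimes b_\tau(y)$. Hence the matrix $p$ has rank at most $4^c$.*

We also use two standard inequalities.

**Fact 2.2.** *(a) (Data processing.) Discarding registers does not increase quantum mutual information. If a projector accepts a bipartite state with probability $a$, and accepts the product of its marginals with probability $b$, then the mutual information is at least $a\log(1/b)-1$.*

*(b) (Lieb–Thirring [LT76].) For $A,B\succeq0$ and an integer $s\ge1$, we have $\operatorname{tr}[(AB)^s]\le\operatorname{tr}[A^sB^s]$.*

### 2.2 Regular random vectors

**Definition 2.3 (Irregularity).** For a random vector $w$ and a Hermitian matrix $\rho$, let
$$\operatorname{irr}_K(w,\rho)=\max_Z\ \mathbb E\,\big\|\mathbb E[ww^\dagger\mid Z]-\rho\big\|_1=\max_Z\sum_z\big\|\mathbb E[1_{Z=z}(ww^\dagger-\rho)]\big\|_1 .$$
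The maximum is over randomized functions $Z$ of the sample point that take at most $2^K$ values. We omit $\rho$ when $\rho=\mathbb E\,ww^\dagger$.

**Lemma 2.4 (Basic properties).**

1. *The maximum is attained by a deterministic $Z$.*
2. *For every linear map $A$, we have $\operatorname{irr}_K(Aw)\le\|A\|^2\operatorname{irr}_K(w)$.*
3. *If $Z$ takes at most $2^{K-1}$ values and $\|B_z\|\le1$ for all $z$, then $\mathbb E\,|\langle w,B_Zw\rangle-\operatorname{tr}(B_Z\rho)|\le2\operatorname{irr}_K(w,\rho)$. The factor $2$ is not needed if the $B_z$ are Hermitian.*
4. *After the measure is reweighted by a density $h\le h_0$, the new value of $\operatorname{irr}_K(w,\rho)$ is at most $h_0$ times the old value of $\operatorname{irr}_{K+1}(w,\rho)$.*

*Proof.* Part 1 holds by convexity, and Part 2 is immediate. For Part 3 with Hermitian $B_z$, append the sign of the difference to $Z$. In general, treat the real and imaginary parts separately. For Part 4, output $Z$ with probability $h/h_0$, and a new symbol otherwise. ∎

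For $\rho\succeq0$ with trace at most $1$ and rank at most $r$, let $H(\rho)=-\operatorname{tr}\rho\ln\rho$. Then $0\le H(\rho)\le1+\ln r$.

**Lemma 2.5 (Entropy decrement).** *Suppose $|w|\le1$, and let $\rho=\mathbb E\,ww^\dagger$ and $\rho_Z=\mathbb E[ww^\dagger\mid Z]$. Then*
$$H(\rho)-\mathbb E\,H(\rho_Z)\ge\tfrac14\big(\mathbb E\|\rho_Z-\rho\|_1\big)^2 .$$
*Consequently, if $w\in\mathbb C^r$ and $\eta>0$, there is a partition into at most $2^{4K(1+\ln r)/\eta^2}$ cells $z$ such that $\mathbb E_z\operatorname{irr}_K(w\mid z)\le\eta$.*

*Proof.* We have
$$H(\rho)-\mathbb E\,H(\rho_Z)=\mathbb E\operatorname{tr}\big[\rho_Z(\ln\rho_Z-\ln\rho)-\rho_Z+\rho\big]\ge\mathbb E\|\sqrt{\rho_Z}-\sqrt\rho\|_F^2\ge\tfrac14\mathbb E\|\rho_Z-\rho\|_1^2 .$$
The second step expands in the two eigenbases and uses $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. The third step uses $A^2-B^2=A(A-B)+(A-B)B$ and Cauchy–Schwarz. Jensen's inequality now gives the first claim.

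For the second claim, as long as the average irregularity exceeds $\eta$, refine every cell by its maximizing $Z$. Each round lowers the average of $H$ by more than $\eta^2/4$. ∎

## 3 A Packing Bound for Product Vectors

In this section we carry out Phase 4. Let $F$ and $G$ be Hilbert spaces. Let $S$ be the orthogonal projector from $(F\otimes G)^{\otimes k}$ onto $\mathrm{Sym}^kF\otimes\mathrm{Sym}^kG$.

**Definition 3.1.** A vector $\varphi\in F\otimes G$ is a *witness* for the unit vectors $(v,t)$ if
$$\langle v\otimes t,\varphi\rangle=1,\qquad\|\varphi\|_{\mathrm{op}}\le2,\qquad|\varphi|^2\le\Gamma^{100}.$$

A witness may be nearly orthogonal to $v\otimes t$ after normalization. Nevertheless, after symmetrization it can replace a constant fraction of the factors of $(v\otimes t)^{\otimes k}$.

**Lemma 3.2 (Replacing copies by witnesses).** *Let $\varphi$ be a witness for $(v,t)$, and let $k\ge\Gamma^{100}$ be a power of two. Put $j=2^{-20}k$ and $\ell=2^{-10}j$. There is a vector $\chi$ with $|\chi|^2\le4^j\Gamma^{100\ell}$ such that*
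$$\big|S(\varphi^{\otimes(j-\ell)}\otimes\chi)-(v\otimes t)^{\otimes k}\big|\le\tfrac14 .$$

*Proof.* **Construction.** Write $P=v\otimes t$ and $\Delta=\varphi-P$, so that $\Delta\perp P$ and $|\Delta|\le|\varphi|$. We truncate the binomial expansion of $(\varphi-\Delta)^{\otimes j}$ by setting
$$\chi=\sum_{i=0}^{\ell}(-1)^i\binom ji\,\varphi^{\otimes(\ell-i)}\otimes\Delta^{\otimes i}\otimes P^{\otimes(k-j)} .$$
Then $|\chi|\le2^j|\varphi|^\ell$, as required. Define vectors $\Phi_n$ by
$$\Phi(\zeta)=S\big((P+\zeta\Delta)^{\otimes j}\otimes P^{\otimes(k-j)}\big)=\sum_n\Phi_n\zeta^n .$$
Substituting $\varphi=P+\Delta$ and using $\binom ji\binom{j-i}{n-i}=\binom jn\binom ni$, we get
$$S(\varphi^{\otimes(j-\ell)}\otimes\chi)=\sum_n\kappa_n\Phi_n,\qquad\kappa_n=\sum_{i=0}^{\ell}(-1)^i\binom ni .$$
Here $\Phi_0=P^{\otimes k}$ and $\kappa_0=1$. Moreover, $\kappa_n=0$ for $1\le n\le\ell$, and $|\kappa_n|\le2^n$ always. By Cauchy's estimate for the coefficients $\Phi_n$, the error is at most
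$$2^{-\ell}\max_{|\zeta|=4}|\Phi(\zeta)| .\tag{1}$$

**Bounding $\Phi$.** Fix $\zeta$ with $|\zeta|=4$. We may enlarge $F$ or $G$ so that their dimensions agree. In suitable orthonormal bases $(v_i)$ of $v^\perp$ and $(t_i)$ of $t^\perp$,
$$\zeta\Delta=\sum_i\big(a_i\,v_i\otimes t+b_i\,v\otimes t_i+\lambda_i\,v_i\otimes t_i\big).$$
Since $\varphi$ is a witness, $\sum|a_i|^2$ and $\sum|b_i|^2$ are at most $64$, each $|\lambda_i|$ is at most $8$, and $\sum|\lambda_i|^2\le16k$.

Identify symmetric tensors with polynomials by $v,t\mapsto1$, $v_i\mapsto X_i$ and $t_i\mapsto Y_i$. Distinct monomials are orthogonal. If $|\alpha|,|\beta|\le k/2$, the squared norm of $X^\alpha Y^\beta$ is
$$\frac{\alpha!\,(k-|\alpha|)!}{k!}\cdot\frac{\beta!\,(k-|\beta|)!}{k!}\le\alpha!\,\beta!\,(2/k)^{|\alpha|+|\beta|}.$$
The vector $\Phi(\zeta)$ corresponds to $\big(1+\sum_i(a_iX_i+b_iY_i+\lambda_iX_iY_i)\big)^j$. Its coefficients are bounded in absolute value by those of $\exp\big(j\sum_i(|a_i|X_i+|b_i|Y_i+|\lambda_i|X_iY_i)\big)$.

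Put $A_i=j\sqrt{2/k}\,|a_i|$, $B_i=j\sqrt{2/k}\,|b_i|$ and $C_i=2j|\lambda_i|/k\le\frac12$. For independent standard complex Gaussians $X,Y$, the monomials $X^aY^b$ are orthogonal with second moments $a!\,b!$. Therefore
$$|\Phi(\zeta)|^2\le\prod_i\mathbb E\big|e^{A_iX+B_iY+C_iXY}\big|^2 .$$
Each factor satisfies
$$\mathbb E\big|e^{AX+BY+CXY}\big|^2=\mathbb E\,e^{2A\operatorname{Re}X+|B+CX|^2}\le\frac{e^{2B^2+A^2/(1-2C^2)}}{1-2C^2}\le e^{2A^2+2B^2+4C^2},$$
where the first step integrates over $Y$, the second uses $|B+CX|^2\le2B^2+2C^2|X|^2$, and the third uses $C\le\frac12$.

Hence $|\Phi(\zeta)|^2\le e^{768j^2/k}=e^{3\ell/4}$. The quantity in Eq. (1) is at most $2^{-\ell}e^{3\ell/8}\le\frac14$, since $\ell\ge8$. ∎

**Lemma 3.3 (Packing bound).** *Let $\dim(F\otimes G)\le2^s$, and let $Q\succeq0$ be an operator on $F\otimes G$. Suppose that each pair $(v_i,t_i)$, for $1\le i\le N$, has a witness $\varphi_i$ with $\varphi_i\varphi_i^\dagger\preceq Q$, and that*
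$$\langle v_i\otimes t_{i'},\,Q(v_i\otimes t_{i'})\rangle\le1/\Gamma\qquad\text{for all }i\ne i'.$$
*Then $\log N\le K_0:=\big\lceil\Gamma^{102}\,2^{2^{23}s/\log\Gamma}\big\rceil$.*

*Proof.* Suppose that $\log N>K_0$. Let $k_0$ be a power of two in $[\Gamma^{100},2\Gamma^{100}]$, and let $h=\lfloor2^{23}s/\log\Gamma\rfloor$. Fix $k\in\{k_0,2k_0,\dots,2^hk_0\}$, and take $j,\ell$ as in Lemma 3.2. Note that $N\ge\Gamma^{j/2}$.

**A test on $k$ copies.** Put $W=4^j\Gamma^{100\ell}\,S(Q^{\otimes(j-\ell)}\otimes I)S$. Let $\Pi$ project onto the eigenspaces of $W$ with eigenvalue greater than $1/16$.

By Lemma 3.2, $(v_i\otimes t_i)^{\otimes k}$ is within $1/4$ of a vector $\psi$ with $\psi\psi^\dagger\preceq W$. Such a vector has $|(I-\Pi)\psi|\le1/4$. So $\Pi$ accepts $(v_i\otimes t_i)^{\otimes k}$ with probability at least $3/4$.

For $i\ne i'$, the vector $(v_i\otimes t_{i'})^{\otimes k}$ is fixed by $S$. Since $\Pi\preceq16W$, it is accepted with probability at most
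$$16\cdot4^j\,\Gamma^{100\ell}\,\Gamma^{-(j-\ell)}\le\Gamma^{-j/2}.$$

**Entropy under doubling.** Let $\omega_k$ be the uniform mixture of the states $(v_i\otimes t_i)^{\otimes k}$, and let $E_k$ be its entropy in bits. The test accepts $\omega_k$ with probability at least $3/4$. It accepts the product of the marginals on $F^{\otimes k}$ and $G^{\otimes k}$ with probability at most $\Gamma^{-j/2}+1/N\le2\Gamma^{-j/2}$. By Fact 2.2(a), the mutual information between these two registers is at least $(j/4)\log\Gamma$.

In $\omega_{2k}$, the $F$-registers of the first $k$ copies and the $G$-registers of the last $k$ copies are jointly in the state $\omega_k$. Data processing gives $2E_k-E_{2k}\ge(j/4)\log\Gamma$, that is,
$$\frac{E_{2k}}{2k}\le\frac{E_k}{k}-2^{-23}\log\Gamma .$$
Over the $h+1$ values of $k$, the total decrease exceeds $s$. This contradicts $0\le E_k/k\le s$. ∎

## 4 A Tail Bound for Mixtures of Product States

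In this section we carry out Phase 3. From now on we set $s=\lceil4\log^2\Gamma\rceil$, so that $K_0=\Gamma^{O(1)}$.

**Theorem 4.1 (Tail bound).** *There is an integer $K=\Gamma^{O(1)}$ with the following property. Let $w\in\mathbb C^d$ and $t\in\mathbb C^{d'}$ be jointly distributed, where $dd'\le2^s$. Suppose that*
$$|w|^2\le\Gamma,\qquad\operatorname{irr}_K(w,I/d)\le\Gamma^{-60},\qquad|t|=1,\qquad\mathbb E\,tt^\dagger=I/d'.$$
*Let $\omega=\mathbb E[ww^\dagger\otimes tt^\dagger]$, and let $Q$ project onto its eigenspaces with eigenvalue greater than $\Gamma^{12}/(dd')$. Then $\operatorname{tr}(Q\omega)\le\Gamma^{-14}$.*

The proof takes the rest of the section. We use the parameters
$$L=\Gamma^{12},\qquad R_0=\Gamma^7,\qquad R=\Gamma^{18},\qquad\eta=\Gamma^{-60}.$$
Denote sample points by $x$. Put $\delta_x=|Q(w_x\otimes t_x)|^2$ and $\delta=\mathbb E\,\delta_x=\operatorname{tr}(Q\omega)$. The definition of $Q$ gives
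$$Q\preceq\frac{dd'}{L}\,\omega,\qquad\frac{\operatorname{tr}Q}{dd'}\le\frac\delta L.\tag{2}$$

Call $x$ *heavy* if $\delta_x\ge\Gamma^{-15}$. For heavy $x$, define the linear functional $b_x(\xi)=\langle Q(w_x\otimes t_x),\xi\rangle/\sqrt{\delta_x}$. It satisfies $|b_x(\xi)|\le|Q\xi|$ and $b_x(w_x\otimes t_x)=\sqrt{\delta_x}$.

### 4.1 Local scalings

A *scaling* is a pair of matrices $M\succeq I_d$ and $M'\succeq I_{d'}$. It defines the norms $|v|_M^2=\langle v,Mv\rangle$ and $|t|_{M'}^2=\langle t,M't\rangle$. Norms without a subscript always refer to the standard inner product.

For heavy $x$, take a singular value decomposition of $b_x$ in the scaled norms. It consists of an $M$-orthonormal basis $(v_i)$, an $M'$-orthonormal basis $(t_i)$, and numbers $\sigma_1\ge\sigma_2\ge\dots\ge0$ such that $b_x(v_i\otimes t_j)=\sigma_i1_{i=j}$. Since $M,M'\succeq I$, we have $\sum\sigma_i^2\le1$. Define
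$$\pi_i=\frac{\sigma_i^{2s}}{\sum_j\sigma_j^{2s}},\qquad\alpha_x=\sum_i\pi_iv_iv_i^\dagger,\qquad\beta_x=\sum_i\pi_it_it_i^\dagger .$$
Both matrices have trace at most $1$. Our potential is
$$\psi_x(M,M')=\frac1s\ln\sum_i\sigma_i^{2s}+|w_x|_M^2+|t_x|_{M'}^2 .$$
We have $\sigma_1^2\ge\delta_x/(|w_x|_M^2|t_x|_{M'}^2)$. Together with $\ln a\le a/2$, this gives
$$\psi_x(M,M')\ge-15\ln\Gamma+\tfrac12\big(|w_x|_M^2+|t_x|_{M'}^2\big),\qquad\psi_x(I,I)\le\Gamma+1.\tag{3}$$

For a set $z$ of sample points, write $\rho_z=\mathbb E[ww^\dagger\mid z]$ and $\tau_z=\mathbb E[tt^\dagger\mid z]$. Suppose that $z$ consists of heavy points and carries a scaling. Then we write $\alpha_z,\beta_z$ for the conditional means of $\alpha_x,\beta_x$. The *gap* $g_z$ is the amount by which $\mathbb E[\psi_x\mid z]$ exceeds its infimum over all scalings.

**Lemma 4.2 (Nearly optimal scalings).** *Both $\operatorname{tr}(\alpha_z-\rho_z)_+$ and $\operatorname{tr}(\beta_z-\tau_z)_+$ are at most $2\sqrt{sg_z}$.*

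*Proof.* We prove the first bound, as the second is symmetric. Let $\Pi$ project onto the positive eigenspaces of $\alpha_z-\rho_z$. Put $e=\operatorname{tr}\Pi(\alpha_z-\rho_z)$ and $\tilde\Pi=M^{-1/2}\Pi M^{-1/2}\preceq I$.

Let $G_x=\sum_i\sigma_i^2M^{1/2}v_iv_i^\dagger M^{1/2}$, whose nonzero eigenvalues are the nonzero $\sigma_i^2$. If we replace $M$ by $M+\lambda\Pi$ with $\lambda\ge0$, the squared singular values become the eigenvalues of $(I+\lambda\tilde\Pi)^{-1}G_x$. We have
$$\operatorname{tr}\big[((I+\lambda\tilde\Pi)^{-1}G_x)^s\big]\le\operatorname{tr}\big[(I+\lambda\tilde\Pi)^{-s}G_x^s\big]\le\operatorname{tr}[G_x^s]\big(1-s\lambda\operatorname{tr}(\Pi\alpha_x)+s^2\lambda^2\big),$$
where the first step is Fact 2.2(b), and the second uses $(1+u)^{-s}\le1-su+s^2u^2$ for $u\ge0$.

So the replacement changes $\mathbb E[\psi_x\mid z]$ by at most $-\lambda e+s\lambda^2$. Taking $\lambda=e/(2s)$ gives $g_z\ge e^2/(4s)$. ∎

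Given a scaling, call a heavy point *good* if $|w_x|_M^2+|t_x|_{M'}^2\le8\Gamma$. For a good point,
$$\sigma_1^2\ge\frac{\delta_x}{16\Gamma^2}\ge\frac{\Gamma^{-17}}{16}.\tag{4}$$
The set $J=\{i:\sigma_i\ge\sigma_1/2\}$ therefore has at most $4/\sigma_1^2\le R$ elements. Its weight is $\pi(J)\ge1-2^s4^{-s}\ge\frac12$. For $i\in J$ put
$$V_i(x)=\sqrt{\pi_i/\pi(J)}\;v_i,\qquad T_i(x)=\sqrt{\pi_i/\pi(J)}\;t_i,$$
and put $V_i=T_i=0$ for the remaining $i\le R$. Then
$$\sum_iV_iV_i^\dagger\preceq2\alpha_x,\qquad\sum_iT_iT_i^\dagger\preceq2\beta_x,\qquad|V_i|_M^2=|T_i|_{M'}^2\le\frac1i,\qquad\sum_i|V_i|_M^2=1.\tag{5}$$
In particular, $V=(V_1,\dots,V_R)\in\mathbb C^{dR}$ has norm at most $1$.

### 4.2 Choosing a partition

We want a partition on whose cells the scalings are nearly optimal and $V$ is regular. Start with one cell for all points that are not heavy, and group the heavy points by $\lfloor\log\delta_x\rfloor$. Put $\kappa=\eta^2/(8s)$ and $K_1=K_0+2$. In one *round*, do the following in every heavy cell:

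1. Choose a scaling with gap at most $\kappa$.
2. Split the cell into its good points and the rest.
3. Refine the good part by Lemma 2.5, so that $\operatorname{irr}_{K_1}(V\mid z)$ is at most $\eta$ on average.

Each new cell inherits the scaling from Step 1. Consider
$$\Psi=\sum_{z\text{ heavy}}\Pr[z]\,\inf_{M,M'}\mathbb E[\psi_x(M,M')\mid z].$$
It does not increase under refinement, and by Eq. (3) it stays in an interval of length $2\Gamma$. We stop after the first round in which $\Psi$ decreases by at most $\kappa$.

There are $\Gamma^{O(1)}$ rounds, and each multiplies the number of cells by at most $2^{\Gamma^{O(1)}}$. We choose $K=\Gamma^{O(1)}$ so that the final partition has at most $2^{K-1}$ cells.

For the final partition, write $\operatorname{Avg}[\cdot]=\sum_{z\text{ good}}\Pr[z]\,(\cdot)$. For a good cell $z$, define
$$\iota_z=\operatorname{irr}_{K_1}(V\mid z),\qquad e_z=\operatorname{tr}(\alpha_z-I/d)_++\operatorname{tr}(\beta_z-\tau_z)_+,\qquad\delta_z=\min_{x\in z}\delta_x .$$

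**Lemma 4.3.** *We have $\operatorname{Avg}[\iota_z]\le\eta$, $\operatorname{Avg}[e_z]\le3\eta$, and $\operatorname{Avg}[\delta_z]\ge(\delta-\Gamma^{-15})/4$.*

*Proof.* The first bound is Step 3.

By Step 1 and the stopping rule, $\sum_{z\text{ heavy}}\Pr[z]\,g_z\le2\kappa$. So each of the two quantities in Lemma 4.2 has average at most $2\sqrt{2s\kappa}=\eta$. The hypothesis on $w$ gives $\mathbb E_z\|\rho_z-I/d\|_1\le\eta$. The second bound follows because $\operatorname{tr}(\cdot)_+$ is subadditive.

In each cell treated in Step 1, Eq. (3) gives $\mathbb E[|w|_M^2+|t|_{M'}^2]\le4\Gamma$. By Markov's inequality, at least half of the mass of the cell is good. Also, $\delta_x$ varies by a factor of at most $2$ within the cell. Since the heavy points contribute at least $\delta-\Gamma^{-15}$ to $\mathbb E\,\delta_x$, the third bound follows. ∎

### 4.3 Singular vectors from independent samples

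Let $\gamma_1,\dots,\gamma_R$ be independent uniform fourth roots of unity. For a good point $x$, put
$$v_x^\gamma=\sum_i\gamma_iV_i(x),\qquad t_x^\gamma=\sum_i\bar\gamma_iT_i(x).$$
These are unit vectors in the scaled norms, and $b_x(v_x^\gamma\otimes t_x^\gamma)\ge\sigma_1/2$. For a good cell $z$, draw $x$ and $x'$ independently from $z$, and define
$$q_z=\mathbb E_{\gamma,x,x'}\big|Q(v_x^\gamma\otimes t_{x'}^\gamma)\big|^2 .$$
We bound $q_z$ from below and from above.

**Lemma 4.4 (Lower bound).** *For every good cell, $q_z\ge\delta_z/(256\Gamma^3)-R\iota_z$.*

*Proof.* It suffices to prove the bound for each fixed $\gamma$. Let $q$ be the expectation for this $\gamma$, and put $u=q+R\iota_z$.

**Sampling a packing.** Draw $N=2^{K_1}$ independent points $x_1,\dots,x_N$ from $z$. Put
$$q_{ii'}=|Q(v_{x_i}^\gamma\otimes t_{x_{i'}}^\gamma)|^2,\qquad\bar q_{i'}=\mathbb E_{x\sim z}|Q(v_x^\gamma\otimes t_{x_{i'}}^\gamma)|^2,\qquad D_i=\max_{i'\ne i}(q_{ii'}-\bar q_{i'})_+ .$$
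Fix all samples except $x_i$. Each $q_{ii'}$ is then a quadratic form of norm at most $1$ in $v_{x_i}^\gamma$, with mean $\bar q_{i'}$. Apply Definition 2.3 with $Z$ equal to the maximizing $i'$, or to a dummy value when $D_i=0$. This gives
$$\mathbb E\,D_i\le\operatorname{irr}_{K_1}(v^\gamma\mid z)\le R\iota_z,$$
where the second step is Lemma 2.4(2).

Hence $\mathbb E[\bar q_i+D_i]\le u$. By Markov's inequality, for some outcome there are at least $N/2$ indices with $\bar q_i+D_i\le2u$. Any two distinct such indices satisfy $q_{ii'}\le D_i+\bar q_{i'}\le4u$.

**Applying the packing bound.** Work in the scaled inner products, and put $r^2=\delta_z/(64\Gamma^2)$. For $x\in z$, Eq. (4) gives $r_x:=b_x(v_x^\gamma\otimes t_x^\gamma)\ge\sigma_1/2\ge r$.

Let $\varphi_x$ be the vector representing the functional $b_x/r_x$. Its largest Schmidt coefficient is at most $2$, and its squared norm is at most $r^{-2}\le64\Gamma^{17}$. So it is a witness for $(v_x^\gamma,t_x^\gamma)$. Moreover, $\varphi_x\varphi_x^\dagger$ is dominated by the operator representing the quadratic form $\xi\mapsto|Q\xi|^2/r^2$.

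Since $N/2>2^{K_0}$, Lemma 3.3 forces $4u/r^2>1/\Gamma$. This is the claimed bound. ∎

**Lemma 4.5 (Upper bound).** *We have $\operatorname{Avg}[q_z]\le16\,\Gamma^{-5}\delta+7\,\Gamma^{-19}$.*

*Proof.* Fix a good cell $z$, and write $V_i=V_i(x)$ and $T_i=T_i(x')$. The constant $1$ and the functions $\gamma_i\bar\gamma_j$ with $i\ne j$ are orthonormal. Therefore
$$q_z\le\mathbb E|Q\xi|^2+n_z,\qquad\text{where}\quad\xi=\sum_iV_i\otimes T_i,\quad n_z=\sum_{i,j}\mathbb E|Q(V_i\otimes T_j)|^2 .$$
By independence and Eq. (5),
$$n_z\le4\operatorname{tr}\big(Q(\alpha_z\otimes\beta_z)\big)\le4\operatorname{tr}\big(Q((I/d)\otimes\tau_z)\big)+4e_z .$$
Since $\operatorname{Avg}[\tau_z]\preceq I/d'$, Eq. (2) and Lemma 4.3 give
$$\operatorname{Avg}[n_z]\le4\delta/L+12\eta.\tag{6}$$

Let $\Pi$ project onto the eigenspaces of $\alpha_z$ with eigenvalue at most $2/d$. Every larger eigenvalue $\lambda$ satisfies $\lambda\le2(\lambda-1/d)$, so $\operatorname{tr}((I-\Pi)\alpha_z)\le2e_z$. Split $\xi=\xi_1+\xi_2+\xi_3$, where
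$$\xi_1=\sum_{i\le R_0}V_i\otimes T_i,\qquad\xi_2=\sum_{i>R_0}(I-\Pi)V_i\otimes T_i,\qquad\xi_3=\sum_{i>R_0}\Pi V_i\otimes T_i .$$

**The first two terms.** Cauchy–Schwarz and Eq. (5) give
$$\mathbb E|Q\xi_1|^2\le R_0n_z,\qquad\mathbb E|\xi_2|^2\le\sum_i\mathbb E|(I-\Pi)V_i|^2\le4e_z.\tag{7}$$

**The third term.** Dropping $\Pi$ and passing to the scaled norms can only increase the length of $\xi_3$. So Eq. (5) gives
$$|\xi_3|^2\le\sum_{i>R_0}|V_i|_M^2\,|T_i|_{M'}^2\le1/R_0 .$$
For $i,j>R_0$, define
$$A_{ij}^z=d\cdot\mathbb E[\Pi V_iV_j^\dagger\Pi],\qquad B_{ij}^z=d'\cdot\mathbb E[T_iT_j^\dagger].$$
By Cauchy–Schwarz and Eq. (5), we have $\|A_{ij}^z\|\le4$, and for every vector $t$,
$$|\langle t,B_{ij}^zt\rangle|\le2d'\langle t,\beta_zt\rangle\le2d'\langle t,\tau_zt\rangle+2d'\langle t,(\beta_z-\tau_z)_+t\rangle.\tag{8}$$

Let $y$ be a fresh sample from the *whole* probability space. By Eq. (2),
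$$L\cdot\mathbb E|Q\xi_3|^2\le dd'\,\mathbb E|\langle w_y\otimes t_y,\xi_3\rangle|^2=\sum_{i,j>R_0}\mathbb E_y\big[\langle w_y,A_{ij}^zw_y\rangle\langle t_y,B_{ij}^zt_y\rangle\big].$$
Suppose that we replace each $\langle w_y,A_{ij}^zw_y\rangle$ by $\operatorname{tr}(A_{ij}^z)/d$. Because $\mathbb E\,t_yt_y^\dagger=I/d'$, the sum becomes exactly $\mathbb E|\xi_3|^2\le1/R_0$.

**The cost of the replacement.** Fix $i$ and $j$, and put
$$D_z(y)=\big|\langle w_y,A_{ij}^zw_y\rangle-\operatorname{tr}(A_{ij}^z)/d\big|\le8\Gamma .$$
The second term of Eq. (8) contributes at most $16\Gamma e_z$ to the cost, which averages to at most $48\Gamma\eta$.

For the first term, define a random cell $Z$ by
$$\Pr[Z=z\mid y]=\Pr[z]\cdot d'\langle t_y,\tau_zt_y\rangle ,$$
where $z$ ranges over all cells. These numbers sum to $1$, since $\sum_z\Pr[z]\,\tau_z=I/d'$ and $|t_y|=1$. Set $A_{ij}^z=0$ on the cells that are not good. By Lemma 2.4(3),
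$$\operatorname{Avg}\Big[\mathbb E_y\big[D_z(y)\cdot2d'\langle t_y,\tau_zt_y\rangle\big]\Big]=2\,\mathbb E\,D_Z(y)\le16\eta .$$
Summing over at most $R^2$ pairs $(i,j)$, we obtain
$$\operatorname{Avg}\big[\mathbb E|Q\xi_3|^2\big]\le\frac1L\Big(\frac1{R_0}+64R^2\Gamma\eta\Big)\le2\Gamma^{-19}.\tag{9}$$

**Combining the terms.** By Eqs. (6), (7) and (9),
$$\operatorname{Avg}[q_z]\le(3R_0+1)(4\delta/L+12\eta)+36\eta+6\Gamma^{-19}\le16\,\Gamma^{-5}\delta+7\,\Gamma^{-19}.\qquad∎$$

### 4.4 Proof of the tail bound

*Proof of Theorem 4.1.* Combining Lemmas 4.3, 4.4 and 4.5, we have
$$\frac{\delta-\Gamma^{-15}}{1024\,\Gamma^3}\le R\eta+16\,\Gamma^{-5}\delta+7\,\Gamma^{-19}.$$
Thus $\delta\le\Gamma^{-15}+2^{14}\Gamma^{-2}\delta+2^{13}\Gamma^{-16}$. For $\Gamma\ge\Gamma_0$ this gives $\delta\le\Gamma^{-14}$. ∎

## 5 Quantum Protocols on Regular Rectangles

In this section we carry out Phase 2. Let $K$ be as in Theorem 4.1. We view the row $p_x=p(x,\cdot)\in L^2(\nu)$ and the column $p^y=p(\cdot,y)\in L^2(\mu)$ as random vectors. Both have norm at most $1$.

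**Theorem 5.1 (Regular rectangles are nearly constant).** *Let $p$ be the acceptance probability of a quantum protocol with $c\le\log^2\Gamma$ qubits. Suppose that, under $\mu\times\nu$, both $\operatorname{irr}_{K+1}(p_x)$ and $\operatorname{irr}_{K+1}(p^y)$ are at most $\eta_0:=\Gamma^{-78}$. Then $\operatorname{Var}_{\mu\times\nu}(p)\le\Gamma^{-1/2}$.*

Throughout the section we assume the hypotheses of the theorem. We also assume, for contradiction, that $\operatorname{Var}(p)>\Gamma^{-1/2}$.

### 5.1 A correlated function with a flat spectrum

**Lemma 5.2.** *There are real orthonormal systems $u_1,\dots,u_d\in L^2(\mu)$ and $v_1,\dots,v_d\in L^2(\nu)$, with $\Gamma^{76}\le d\le4^c$, such that:*

1. *The function $g(x,y)=d^{-1/2}\sum_au_a(x)v_a(y)$ satisfies $\mathbb E[gp]\ge\Gamma^{-1/2}$.*
2. *The vector $w_x=d^{-1/2}(u_a(x))_a$ satisfies $|w|^2\le\Gamma$ and $\operatorname{irr}_{K+1}(w,I/d)\le\Gamma^{-77}$. The same holds for $d^{-1/2}(v_a(y))_a$.*

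*Proof.* Take a real singular value decomposition $p(x,y)=\sum_a\sigma_au_a(x)v_a(y)$, with $\sigma_1\ge\sigma_2\ge\cdots$. Since $p\ge0$, we may take $u_1,v_1\ge0$.

**The first term is nearly constant.** Apply Lemma 2.4(3) to $p_x$ with the matrices $v_1v_1^\dagger$, $v_2v_2^\dagger$ and $v_1v_2^\dagger+v_2v_1^\dagger$. This gives
$$\sigma_1^2\,\mathbb E|u_1^2-1|\le\eta_0,\qquad\sigma_2^2\,\mathbb E|u_2^2-1|\le\eta_0,\qquad2\sigma_1\sigma_2\,\mathbb E|u_1u_2|\le\eta_0.\tag{10}$$
As $u_1\ge0$, we have $(u_1-1)^2\le|u_1^2-1|$. The same argument applies to $v_1$. So $\sigma_1u_1v_1$ is within $2\sqrt{\eta_0}$ of the constant $\sigma_1$ in $L^2$. It follows that $\sum_{a\ge2}\sigma_a^2\ge\frac12\Gamma^{-1/2}$.

**The other singular values are small.** Pointwise, $u_1^2+u_2^2\le2|u_1u_2|+|u_1^2-u_2^2|$. Taking expectations and using Eq. (10), we get $2\le3\eta_0/\sigma_2^2$. Hence $\sigma_2^2\le2\eta_0$.

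**Choosing a band.** By Fact 2.1, the values $\sigma_a^2\le4^{-c-1}\Gamma^{-1/2}$ sum to at most $\frac14\Gamma^{-1/2}$. The remaining values with $a\ge2$ lie in at most $s$ dyadic intervals $(\theta/2,\theta]$. So one interval contains $d$ of them, where
$$d\theta\ge\frac{\Gamma^{-1/2}}{4s}\ge\frac2\Gamma .$$
Keep these $d$ indices and renumber them. Since $\theta\le4\eta_0$, we have $d\ge\Gamma^{76}$. Also,
$$\mathbb E[gp]=d^{-1/2}\sum_a\sigma_a\ge\sqrt{d\theta/2}\ge\Gamma^{-1/2}.$$
Finally, $w_x$ is the image of $p_x$ under a linear map of squared norm at most $2/(d\theta)\le\Gamma$, and $\mathbb E\,ww^\dagger=I/d$. Part 2 now follows from Lemma 2.4(2). ∎

### 5.2 Truncating the multiplication maps

Let $\Omega(x,y)\in\mathcal H_A\otimes\mathcal H_B$ be a unit vector for every $(x,y)$. We regard $\Omega$ as a single unit vector in $L^2(\mu;\mathcal H_A)\otimes L^2(\nu;\mathcal H_B)$. Let $\Theta=d^{-1/2}\sum_ae_a\otimes e_a$ be shared between the two sides. Define
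$$\mathsf M_A(e_a\otimes f)=u_af,\qquad\mathsf M_B(e_a\otimes h)=v_ah$$
for $f\in L^2(\mu;\mathcal H_A)$ and $h\in L^2(\nu;\mathcal H_B)$. Then
$$(\mathsf M_A\otimes\mathsf M_B)(\Theta\otimes\Omega)=g\,\Omega .$$

**Definition 5.3.** An operator $A$ with the same domain and codomain as $\mathsf M_A$ is a *truncation for $\Omega$* if
$$\|A\|^2\le s\Gamma^{12}\qquad\text{and}\qquad\big|((\mathsf M_A-A)\otimes I)(\Theta\otimes\Omega)\big|^2\le3\Gamma^{-14}.$$
Truncations of $\mathsf M_B$ are defined symmetrically.

**Lemma 5.4 (Truncations exist).** *If $\Omega$ has Schmidt rank at most $4^c$, then both $\mathsf M_A$ and $\mathsf M_B$ have truncations for $\Omega$.*

*Proof.* We treat $\mathsf M_A$. Let $\Omega=\sum_b\lambda_bf_b\otimes h_b$ be a Schmidt decomposition. Since $|\Omega(x,y)|=1$, we have $\sum_b\lambda_b^2|f_b(x)|^2=1$ for every $x$. The squared error of an operator $A$ equals
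$$\frac1d\sum_{a,b}\lambda_b^2\,\big|(\mathsf M_A-A)(e_a\otimes f_b)\big|^2.\tag{11}$$

Group the indices $b$ into classes according to the dyadic interval $(\theta/2,\theta]$ that contains $\lambda_b^2$. The *mass* of a class is the sum of its $\lambda_b^2$. Call a class *significant* if its mass is at least $\Gamma^{-16}$.

At most $s$ classes have $\theta\ge4^{-c}\Gamma^{-16}$, and all other classes together have mass less than $\Gamma^{-16}$. So there are at most $s$ significant classes, and the rest have total mass at most $(s+1)\Gamma^{-16}$.

**Significant classes.** Fix such a class $J$, and let $d'=|J|$. Fix an orthonormal basis of $\mathcal H_A$, indexed by $i$, and put $f(x,i)=(f_b(x)_i)_{b\in J}\in\mathbb C^{d'}$. Give the point $(x,i)$ probability $\mu(x)|f(x,i)|^2/d'$, and attach to it the vectors
$$w=w_x,\qquad t=\overline{f(x,i)}\,/\,|f(x,i)| .$$
The $f_b$ are orthonormal, so $\mathbb E\,tt^\dagger=I/d'$. The marginal of $x$ has density at most $2/(\theta d')\le2\Gamma^{16}$ with respect to $\mu$. By Lemma 2.4(4) and Lemma 5.2, under this measure
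$$\operatorname{irr}_K(w,I/d)\le2\Gamma^{16}\cdot\Gamma^{-77}\le\Gamma^{-60}.$$
Also $dd'\le16^c\le2^s$. Thus Theorem 4.1 applies, and we let $\omega$ and $Q$ be as there.

On $\mathbb C^d\otimes\operatorname{span}\{f_b:b\in J\}$, expanding the definitions gives $|\mathsf M_A\xi|^2=dd'\langle\xi,\omega\xi\rangle$. Define $A=\mathsf M_A(I-Q)$ on this subspace. Its squared norm there is at most $\Gamma^{12}$. The contribution of $J$ to Eq. (11) is at most
$$\theta d'\operatorname{tr}(Q\omega)\le2\Gamma^{-14}\cdot\operatorname{mass}(J).$$

**The remaining directions.** Define $A=0$ on the orthogonal complement of these subspaces. For each $b$,
$$\frac1d\sum_a|u_af_b|^2=\mathbb E_x\big[|w_x|^2|f_b(x)|^2\big]\le\Gamma .$$
So the other classes contribute at most $(s+1)\Gamma^{-15}\le\Gamma^{-14}$ to Eq. (11).

The total squared error is at most $3\Gamma^{-14}$. The operator $A$ is a sum of at most $s$ operators with orthogonal domains, so $\|A\|^2\le s\Gamma^{12}$. ∎

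### 5.3 The hybrid argument

*Proof of Theorem 5.1.* **Uncomputing.** Extend the protocol as follows. Run it without the final measurement, copy the output qubit to a fresh qubit with a CNOT gate, and run the protocol backwards. The extended protocol sends $2c$ qubits and has $T\le5c$ steps. Each step is a local unitary, possibly followed by sending a qubit.

Let $\Omega_m(x,y)$ be the state after $m$ steps. By Fact 2.1, $\Omega_m$ has Schmidt rank at most $4^c$. The amplitude of $|0\cdots0\rangle|1\rangle$ in $\Omega_T(x,y)$ is exactly $p(x,y)$. Let $\Xi$ be the constant function with value $|0\cdots0\rangle|1\rangle$. It is a unit vector that is a product across the two sides, and
$$\langle\Xi,g\,\Omega_T\rangle=\mathbb E[gp]\ge\Gamma^{-1/2}.\tag{12}$$

**Induction.** We construct truncations $A_m,B_m$ for $\Omega_m$ such that
$$\big|g\,\Omega_m-(A_m\otimes B_m)(\Theta\otimes\Omega_m)\big|\le2m\sqrt{3s}/\Gamma.\tag{13}$$
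For $m=0$, compose $\mathsf M_A$ and $\mathsf M_B$ with the projectors onto $\mathbb C^d$ tensored with the constant function $|0\cdots0\rangle$. These operators have norm $1$ and make no error.

Suppose that step $m+1$ is Alice's, the other case being symmetric. Let $U$ be her unitary, controlled by $x$. Since $\mathsf M_A$ multiplies by scalar functions of $x$, it intertwines with $U$, that is, $U\mathsf M_A=\mathsf M_A(I\otimes U)$. It also acts as the identity on the qubit that she sends.

Let $B_{m+1}$ be $B_m$ tensored with the identity on that qubit, if there is one. Its norm and its error are unchanged, so it is a truncation for $\Omega_{m+1}$. Let $A_{m+1}$ be given by Lemma 5.4. We pass from $m$ to $m+1$ in three moves:

1. Replace $A_m$ by $\mathsf M_A$. This moves the vector by at most $\|B_m\|\sqrt{3\Gamma^{-14}}\le\sqrt{3s}/\Gamma$.
2. Apply $U$ and send the qubit. This maps $g\,\Omega_m$ to $g\,\Omega_{m+1}$, and maps $(\mathsf M_A\otimes B_m)(\Theta\otimes\Omega_m)$ to $(\mathsf M_A\otimes B_{m+1})(\Theta\otimes\Omega_{m+1})$. Distances are preserved.
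3. Replace $\mathsf M_A$ by $A_{m+1}$. This again moves the vector by at most $\sqrt{3s}/\Gamma$.

This proves Eq. (13).

**Contradiction.** Every Schmidt coefficient of $\Theta\otimes\Omega_T$ is at most $d^{-1/2}$, and $(A_T\otimes B_T)^\dagger\Xi$ is a product vector of norm at most $s\Gamma^{12}$. Therefore
$$\Gamma^{-1/2}\le\frac{s\Gamma^{12}}{\sqrt d}+\frac{10c\sqrt{3s}}{\Gamma}=O\Big(\frac{\log^3\Gamma}{\Gamma}\Big),$$
where the first step uses Eqs. (12) and (13), and the second uses $d\ge\Gamma^{76}$ and $c,s=O(\log^2\Gamma)$. This is false for $\Gamma\ge\Gamma_0$. ∎

## 6 The Classical Protocol

In this section we carry out Phase 1 and prove the main results.

**Theorem 6.1 (Simulation).** *Let $p$ be the acceptance probability of a quantum protocol with $c$ qubits, let $\mu\times\nu$ be a product distribution, and let $\epsilon\in(0,1)$. There is a deterministic classical protocol that $\epsilon$-simulates it and has worst-case cost $2^{O(\sqrt c)}\cdot\epsilon^{-O(1)}$. The implied constants are absolute.*

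*Proof.* Let $\Gamma=\lceil\max\{\Gamma_0,\,2^{\sqrt c},\,4/\epsilon^4\}\rceil$, and let $K$ and $\eta_0$ be as in Theorem 5.1.

**Protocol.** The players maintain the rectangle of inputs consistent with the transcript. The conditional distribution on it is again a product distribution, known to both. They repeat the following at most $T=\lceil8(1+2c)/(\eta_0\epsilon)^2\rceil$ times, computing everything under the current conditional distribution:

1. If $\operatorname{irr}_{K+1}(p_x)>\eta_0$, Alice sends the value of a deterministic maximizer $Z(x)$, which exists by Lemma 2.4(1).
2. Otherwise, if $\operatorname{irr}_{K+1}(p^y)>\eta_0$, Bob does the same.
3. Otherwise, they stop.

The output $\tilde p$ is the conditional mean of $p$ on the final rectangle.

**Error.** The matrices $\mathbb E\,p_xp_x^\dagger$ and $\mathbb E\,p^y(p^y)^\dagger$ have the same nonzero eigenvalues, namely the squared singular values of $p$ under the current distribution. So they have the same value of $H$. By Fact 2.1, this value lies in $[0,1+2c]$.

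A message from one player leaves the other player's distribution unchanged. By Lemma 2.5, each message therefore lowers $H$ by at least $\eta_0^2/4$ in expectation. The expected number of messages is thus at most $4(1+2c)/\eta_0^2$, and the probability of sending $T$ messages is at most $\epsilon^2/2$.

In every other case the players stop in Step 3. By Theorem 5.1, the conditional variance of $p$ is then at most $\Gamma^{-1/2}\le\epsilon^2/2$. Hence $\mathbb E(p-\tilde p)^2\le\epsilon^2$.

**Cost.** The players send at most $T(K+1)=\Gamma^{O(1)}=2^{O(\sqrt c)}\epsilon^{-O(1)}$ bits. ∎

The passage to correlated inputs is the standard substate argument, as used in [BGK15].

**Corollary 6.2 (Computing Boolean functions).** *Let $f$ be a total or partial Boolean function, and let $\mathcal D$ be a distribution on its domain under which $I(x:y)\le k$. Suppose that a quantum protocol with $c$ qubits computes $f$ with error $\delta$ under $\mathcal D$. Then, for every $\epsilon\in(0,1)$, a deterministic classical protocol computes $f$ with error at most $\delta+2\epsilon$ under $\mathcal D$, using $2^{O(\sqrt c+(k+1)/\epsilon)}$ bits. If $\mathcal D$ is a product distribution, then $2^{O(\sqrt c)}\epsilon^{-O(1)}$ bits suffice.*

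*Proof.* Let $\mu$ and $\nu$ be the marginals of $\mathcal D$, and put $\Lambda(x,y)=\log\frac{\mathcal D(x,y)}{\mu(x)\nu(y)}$. Under $\mathcal D$, the mean of $\Lambda$ is at most $k$. The mean of its negative part is at most $1$, because $r\log(1/r)\le1$ for $r\in(0,1]$. By Markov's inequality, $\Pr_{\mathcal D}[\Lambda>(k+1)/\epsilon]\le\epsilon$.

The acceptance probability $p$ is defined on all pairs of inputs, including those outside the domain of $f$. Apply Theorem 6.1 under $\mu\times\nu$ with accuracy $\epsilon\,2^{-(k+1)/\epsilon}$. Then
$$\mathbb E_{\mathcal D}|p-\tilde p|\le\epsilon+2^{(k+1)/\epsilon}\,\mathbb E_{\mu\times\nu}|p-\tilde p|\le2\epsilon .$$
If $\mathcal D=\mu\times\nu$, accuracy $\epsilon$ already gives this bound.

Outputting $1$ with probability $\tilde p$ has error at most $\delta+2\epsilon$. Choosing the better of the two outputs at each leaf makes the protocol deterministic and does not increase the error. ∎
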